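# Modality, spectrum and signature of isolated hypersurface singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** A singularity has modality zero if and only if its quadratic form is negative definite, and if and only if its spectrum has length less than one. We prove inequalities, valid for every isolated hypersurface singularity, that extend these equivalences to arbitrary modality. If $s$ is the number of spectral numbers at most $(n-1)/2$, then the modality lies between $s$ and $2^{\operatorname{corank}}s$. The modality is at least $(\mu_0+\mu_+)/2$, and it is bounded above in terms of $\mu_0+\mu_+$ alone. For surfaces it lies between $p_g$ and $8p_g$.

## 1. Introduction

Let $f:(\mathbb C^n,0)\to(\mathbb C,0)$ have an isolated critical point. Write $J$ for its Jacobian ideal, $Q=\mathbb C\{x\}/J$, and $\mu=\dim Q$. Choose polynomials $e_1,\dots,e_\mu$ forming a basis of $Q$, and identify $Q$ with the parameter space of the miniversal unfolding $F_\lambda=f+\sum\lambda_ie_i$.

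Let $S$ be the germ of the set of $\lambda$ for which $F_\lambda$ has a critical point with Milnor number $\mu$ and critical value $0$. Let $C(S)\subset Q$ be its tangent cone. By Gabrielov [Ga], the modality of $f$ is
$$\operatorname{mod}f=\dim S=\dim C(S).$$

We normalize the spectrum $\alpha_1\le\dots\le\alpha_\mu$ to lie in $(0,n)$, so that it is symmetric about $n/2$. It records the jumps of a decreasing filtration $V^\bullet Q$ by ideals. Put
$$I=V^{>(n-1)/2}Q,\qquad s=s(f)=\dim Q/I=\#\{i:\alpha_i\le (n-1)/2\}.$$
Thus $s=0$ exactly when the spectrum has length less than one.

Let $(\mu_+,\mu_0,\mu_-)$ be the inertia indices of the intersection form of a suspension with $n\equiv3\pmod 4$, and put $\nu=\nu(f)=\mu_0+\mu_+$. For $n=3$ one has $s=p_g$, the geometric genus [Sa1], and $\nu=2p_g$ [Du].

### Previously known results

The equivalence
$$\operatorname{mod}f=0\iff \nu=0\iff s=0\iff\text{the monodromy group is finite}\tag{1}$$
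is the core of Entov's main theorem [En, Theorem I]. It goes back to Tjurina [Tj] and Arnold [Ar]; Entov proved it without normal forms. Beyond modality zero, the following results are known.

* Entov and Steenbrink showed that $[f]\in C(S)$ [En, Theorem 1]. The same argument gives $fQ\subset C(S)$. This gives no information when $f$ is quasihomogeneous.
* Varchenko [V1] proved $\operatorname{mod}f\le\#\{i:\alpha_i\ge\alpha_1+1\}$, with equality for quasihomogeneous $f$. The right side is unbounded even when $s=1$, for example on the series $J_{3,p}$. Varchenko and Chmutov [VC] gave a necessary condition for membership in $C(S)$, recalled in §6.
* Singularities whose spectrum has length exactly one are simple elliptic or cusp singularities; see [JKSY2] for references.
* Yoshinaga and Watanabe [YW] compared $p_g$ with modality in the quasihomogeneous case. Okuma [Ok] related modality to the second plurigenus for certain surface singularities.

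To my knowledge, no lower bound for the modality that grows with $s$, $\nu$ or $p_g$ was known for arbitrary singularities, even for surfaces.

### New results

**Theorem A.** *For every isolated hypersurface singularity,*
$$fQ+\operatorname{Ann}(I)\ \subset\ C(S)\ \subset\ \operatorname{Ann}(I^2).$$

**Theorem B.** *If $f$ has corank $\kappa$, then*
$$\frac{\mu_0+\mu_+}{2}\ \le\ s\ \le\ \operatorname{mod}f\ \le\ \dim Q/I^2\ \le\ 2^\kappa s\ \le\ 16s^2 .$$
*Every irreducible component of $S$ has dimension at least $s$. For surface singularities in $\mathbb C^3$,*
$$p_g\le\operatorname{mod}f\le 8p_g .$$

**Theorem C.** *There is a function $B$, independent of $n$, with $\operatorname{mod}f\le B(\mu_0+\mu_+)$ for all $f$. Consequently, on any set of singularities, if one of the three invariants $\operatorname{mod}$, $\nu$, $s$ is bounded, then all three are.*

No homogeneity, nondegeneracy or smoothness of $S$ is assumed. The main new point is the first inclusion of Theorem A. The second is a short deduction from the Varchenko–Chmutov condition and duality. We use (1) and the ADE normal forms as inputs, and we do not compute $B$.

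To prove the first inclusion, we consider a one-parameter Morsification whose critical values are $O(t^r)$. A vanishing theorem extends each $g\in\operatorname{Ann}(I)$ over this family, with a bound at each critical point in terms of the size of a polydisc around it (§3). A monodromy argument shows that, unless $f$ is simple, these polydiscs can be taken large (§4). Together these show that moving in the direction $g$ changes the critical values at a rate $O(t^r)$. Integrating this estimate produces points of $S$ (§5).

## 2. Standard facts

Adding a square to $f$ preserves $Q$ and $S$ and shifts $V$ by $1/2$ [SS]. By this and finite determinacy, we assume throughout that
$$f\text{ is a polynomial},\qquad n=2k+1,\qquad k\text{ is odd}.$$

**(F1) Topology** [AGV, Ga]. The monodromy group acts transitively, up to sign, on the vanishing cycles, and these generate the Milnor lattice. If all critical values of $F_\lambda$ are zero, then $F_\lambda$ has a single critical point, so $\lambda\in S$.

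**(F2) Duality** ([Sa2]; see also [JKSY1, Proposition 1.4] and [JKSY2, §2]). The $V^\alpha Q$ are ideals, and $V^\alpha Q$ is the orthogonal complement of $V^{>n-\alpha}Q$ for the residue pairing. The orthogonal complement of any ideal is its annihilator. Hence
$$\operatorname{Ann}(I)=V^{k+1}Q,\qquad \dim\operatorname{Ann}(I)=s,\qquad\dim\operatorname{Ann}(I^2)=\dim Q/I^2 .$$

**(F3) Signature** [St1]. The intersection form is nondegenerate on the sum of the generalized eigenspaces of the monodromy with eigenvalue different from $1$. Its negative index there is the number of nonintegral $\alpha_i$ with $\lfloor\alpha_i\rfloor$ odd. Its positive index there is the number with $\lfloor\alpha_i\rfloor$ even.

**(F4) Semicontinuity.** Neither $s$ nor $\nu$ increases under a small deformation. For $s$ this follows from [St2]. For $\nu$ it follows from the embedding of Milnor lattices, since $\nu$ is the largest dimension of a positive semidefinite subspace.

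In particular, let $f_0$ be a quasihomogeneous isolated singularity of degree $1$, and suppose all monomials of $f$ have weight at least $1$. Then $s(f)\ge s(f_0)$ and $\nu(f)\ge\nu(f_0)$. Indeed, $f+\varepsilon f_0$ is semiquasihomogeneous with the same weights for general $\varepsilon$.

## 3. An extension theorem

Let $X\subset\mathbb C^n$ be a small polydisc, $U=X\setminus\{0\}$, and $Z=\{f=0\}$. All modifications below are algebraic, so the algebraic results quoted apply over polydiscs by relative GAGA.

Let $\pi:Y\to X$ be a log resolution of $Z$ that is an isomorphism over $U$, and let $D=(\pi^*Z)_{\rm red}$. We use four known results.

**(H1)** Write the Hodge filtration as $F_j\mathcal O_X(*Z)=I_j(Z)f^{-j-1}$. The ideals $I_j(Z)$ are trivial on $U$. The ideals $I_k(Z)$ and $V^{k+1}Q$ have the same image in $Q/fQ$ ([Sa3, Theorem 1], [JKSY1, Proposition 1.4]).

**(H2)** We have $R^q\pi_*\Omega_Y^p(\log D)=0$ for $p+q>n$ [MP2, Corollary C]. Moreover, $R\pi_*\Omega_Y^{k+1}(\log D)[-k-1]$ is canonically isomorphic to the graded de Rham complex
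$$\mathcal G=\big[\Omega_X^{k+1}\otimes \mathrm{gr}^F_0\mathcal O(*Z)\to\dots\to\Omega_X^{n}\otimes \mathrm{gr}^F_k\mathcal O(*Z)\big],$$
placed in degrees $k+1,\dots,n$ (Saito; see [MP1, §6]).

**(H3)** Let $\Pi:W\to W_0$ be projective with $W$ smooth. Let $\mathcal D$ be a simple normal crossing divisor on $W$, and let $A$ be a $\Pi$-ample $\mathbb Q$-divisor whose fractional part is supported on $\mathcal D$. Then [AMPW, §2.1]
$$R^q\Pi_*\big(\Omega^p_W(\log\mathcal D)(\lceil A\rceil-\mathcal D)\big)=0\qquad(p+q>\dim W).$$

**(H4)** Let $P_0$ be a smooth divisor in a smooth variety $P$. Let $\sigma:P'\to P$ be a log resolution of $(P,P_0)$ that is an isomorphism off $P_0$. Then $R\sigma_*\Omega^p_{P'}(\log\sigma^{-1}P_0)=\Omega^p_P(\log P_0)$ [MP1, Theorem 31.1].

Consider the truncated Koszul complex
$$\mathcal C=\big[\Omega_X^{k+1}\xrightarrow{df\wedge}\dots\xrightarrow{df\wedge}\Omega_X^n\big]$$
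in degrees $k+1,\dots,n$. Its terms have depth $n$ and lie in degrees at least $2$. So its local hypercohomology at $0$ vanishes in degrees at most $n+1$, and
$$\mathbb H^n(U,\mathcal C)=\mathbb H^n(X,\mathcal C)=Q\,dx.\tag{2}$$

Put $\mathcal Z^p=\frac{df}{f}\wedge\Omega_Y^{p-1}(\log D)$. Over $U$ we have $f\mathcal Z^{k+1}=df\wedge\Omega_U^k$, and $\mathcal C|_U$ resolves this sheaf. Restriction to $U$ therefore defines a map
$$\rho:H^k(Y,f\mathcal Z^{k+1})\longrightarrow\mathbb H^n(U,\mathcal C)=Q.$$

**Lemma 1.** $V^{k+1}Q\subset\operatorname{im}\rho+fQ$.

*Proof.* The section $df/f$ of $\Omega^1_Y(\log D)$ vanishes nowhere, so there are exact sequences
$$0\to\mathcal Z^p\to\Omega_Y^p(\log D)\to\mathcal Z^{p+1}\to0.$$
By (H2) and descending induction on $p$, we get $H^q(Y,\mathcal Z^p)=0$ for $p+q>n$. Hence the map
$$H^k(Y,\mathcal Z^{k+1})\longrightarrow H^k(Y,\Omega_Y^{k+1}(\log D))=\mathbb H^n(X,\mathcal G)\tag{3}$$
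is surjective.

Let $\mathcal P$ be the analogue of $\mathcal G$ for the pole order filtration $f^{-j-1}\mathcal O_X$. The natural map $\mathcal G\to\mathcal P$ is an isomorphism over $U$. The terms of $\mathcal P$ have depth at least $n-1$ and lie in degrees at least $2$. So the restriction map
$$Q/fQ=\mathbb H^n(X,\mathcal P)\longrightarrow\mathbb H^n(U,\mathcal P)$$
is injective.

Define a chain map $\mathcal C\to\mathcal P$ by sending $\eta\in\Omega^{k+1+j}$ to $(-1)^jj!\,\eta/f^{j+1}$. Over $U$ it represents the map $f\mathcal Z^{k+1}\to\Omega^{k+1}(\log Z)$ given by division by $f$.

Now take $g\in I_k(Z)$. Lift the class of $g\,dx/f^{k+1}$ through (3), and multiply the lift by $f$ to obtain $\xi_0\in H^k(Y,f\mathcal Z^{k+1})$. Comparing classes in $\mathbb H^n(U,\mathcal P)$ gives $(-1)^kk!\,\rho(\xi_0)\equiv g$ modulo $fQ$. The lemma follows from (H1). ∎

The use of vanishing in the next proof is modelled on the restriction theorems for multiplier ideals and Hodge ideals of Esnault–Viehweg and Mustaţă–Popa.

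**Proposition 2.** *Let $F\in\mathbb C\{x,t\}$ satisfy $F(x,0)=f$. Let $c\ge1$ be an integer and $g\in V^{k+1}Q$. There is $G\in\mathbb C\{x,t\}$, with $G(x,0)\equiv g$ modulo $J+(f)$, that has the following property.*

*Suppose $\psi\in t\,\mathbb C\{t\}[y_1,\dots,y_n]^n$ satisfies $F(\psi,t)\in(t^c)$, and $p(t)=\psi(0,t)$ is a critical point of $F(\cdot,t)$ for all small $t$. Then*
$$\operatorname{ord}_tG(p(t),t)+\operatorname{ord}_t\det\frac{\partial\psi}{\partial y}(0,t)\ \ge\ (k+1)c .$$

*Proof.* **Step 1: a resolution.** Let $\mathcal X=X\times\Delta$, with $\Delta$ a small $t$-disc, and put $\mathfrak a=(F)+(x,t)^c$. This ideal has finite colength, so it is generated by polynomials. The divisor $t(f-t)=0$ has simple normal crossings off the origin. Choose a log resolution $\Pi:\mathcal Y\to\mathcal X$ of $\mathfrak a$ and of this divisor, by blow-ups with centres over the origin.

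Write $\mathfrak a\mathcal O_{\mathcal Y}=\mathcal O(-\mathcal N)$. The support of $\mathcal N$ is $\mathcal E=\Pi^{-1}(0)_{\rm red}$. Let $Y$ be the strict transform of $\{t=0\}$, and put $\mathcal D=Y+\mathcal E$. Then $Y\to X$ is a log resolution of $Z$ of the kind used above.

Define locally free sheaves $\Omega^p_{\rm rel}$ by the exact sequences
$$0\to\Omega^{p-1}_{\rm rel}\xrightarrow{\ dt/t\,\wedge\ }\Omega^p_{\mathcal Y}(\log\mathcal D)\to\Omega^p_{\rm rel}\to0.\tag{4}$$
Their restrictions to $Y$ are $\Omega_Y^p(\log\mathcal E|_Y)$. Since $F$ is a section of $\mathcal O(-\mathcal N)$, its differential is a section of $\Omega^1_{\rm rel}(-\mathcal N)$. We obtain a complex
$$\mathcal K=\big[\Omega^{k+1}_{\rm rel}(-\mathcal N)\xrightarrow{dF\wedge}\Omega^{k+2}_{\rm rel}(-2\mathcal N)\to\dots\to\Omega^n_{\rm rel}(-(k+1)\mathcal N)\big]$$
in degrees $k+1,\dots,n$.

**Step 2: vanishing.** The divisor $-\mathcal N$ is $\Pi$-nef, and there is a $\Pi$-ample divisor $A_0$ supported on $\mathcal E$. For an integer $j\ge1$ and rational numbers $0<\delta'\ll\delta\ll1$, the divisor
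$$A=-(j-\delta)\mathcal N+\delta'A_0$$
is $\Pi$-ample, and $\lceil A\rceil-\mathcal D=-j\mathcal N-Y$. By (H3),
$$H^q\big(\mathcal Y,\Omega^p_{\mathcal Y}(\log\mathcal D)(-j\mathcal N-Y)\big)=0\qquad(p+q>n+1).$$
Descending induction on $p$ in (4) gives
$$H^q\big(\mathcal Y,\Omega^p_{\rm rel}(-j\mathcal N-Y)\big)=0\qquad(p+q>n).$$
Thus $\mathbb H^{n+1}(\mathcal Y,\mathcal K(-Y))=0$, and the restriction map $\mathbb H^n(\mathcal Y,\mathcal K)\to\mathbb H^n(Y,\mathcal K|_Y)$ is surjective.

**Step 3: construction of $G$.** By Lemma 1, choose $\xi_0\in H^k(Y,f\mathcal Z^{k+1})$ with $\rho(\xi_0)\equiv g$ modulo $fQ$. On $Y$, the divisor of $f$ is at least $\mathcal N|_Y$ plus the strict transform of $Z$. Hence $f\mathcal Z^{k+1}$ is a subsheaf of $\mathcal K^{k+1}|_Y$, and it is killed by $df\wedge$. So $\xi_0$ defines a class in $\mathbb H^n(Y,\mathcal K|_Y)$. Lift this class to $\xi\in\mathbb H^n(\mathcal Y,\mathcal K)$.

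Over $\mathcal X\setminus\{0\}$, the complex $\mathcal K$ is the truncated relative Koszul complex of $F$. By the depth argument used for (2), the restriction of $\xi$ to $\mathcal X\setminus\{0\}$ is the class of $G\,dx$ for some $G\in\mathcal O(\mathcal X)$. Restricting further to $U\times\{0\}$ shows that $G(x,0)=\rho(\xi_0)$ in $Q$.

**Step 4: the estimate.** Let $\Psi=(\psi,t):P\to\mathcal X$, where $P$ is a small polydisc with coordinates $(y,t)$. After a log resolution $\sigma:P'\to P$ with centres over $t=0$, this map lifts to $\Psi':P'\to\mathcal Y$.

The hypotheses give $\Psi^*\mathfrak a\subset(t^c)$. Therefore pull-back by $\Psi'$ maps $\mathcal K$ to the complex with terms $t^{(p-k)c}\Omega^p_{P',\rm rel}$, for $k+1\le p\le n$, and differential $d(F\circ\Psi)\wedge$. By (H4) and induction on $p$ in the analogue of (4),
$$R\sigma_*\Omega^p_{P',\rm rel}=\Omega^p_{P/\Delta}.$$
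Since $P$ is Stein, $\Psi'^*\xi$ is represented by a form $t^{(k+1)c}\,b\,dy$ with $b\in\mathcal O(P)$.

On the Stein open set $\{t\ne0\}\subset P$, the same class is represented by $\Psi^*(G\,dx)$. So on that set
$$(G\circ\Psi)\det(\partial\psi/\partial y)\,dy=t^{(k+1)c}\,b\,dy+d_y(F\circ\Psi)\wedge\eta$$
for some holomorphic relative form $\eta$. The last term vanishes at $y=0$, because $p(t)$ is a critical point. This proves the estimate. ∎

## 4. Large polydiscs around critical points

In this section and the next, **$f$ is not simple**.

A *Morse arc* is a family $F(x,t)=F_{\lambda(t)}(x)$, with $\lambda$ holomorphic and $\lambda(0)=0$, such that for small $t\neq0$ the function $F_t=F(\cdot,t)$ has $\mu$ distinct critical values. After a substitution $t\mapsto t^m$, we assume that the critical points $p_j(t)$ are holomorphic. Put
$$u_j=F(p_j(t),t),\qquad r=\min_j\operatorname{ord}_tu_j .$$
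Since $\mu\ge2$, the number $r$ is a positive integer.

Let $R=\bigcup_m\mathbb C\{t^{1/m}\}$, with valuation $v$ normalized by $v(t)=1$. Its fraction field is algebraically closed. For a power series $H$ in $y$, the inequality $v(H)\ge a$ means that every coefficient has valuation at least $a$.

**Proposition 3.** *Let $p$ be one of the critical points of a Morse arc, and let $\gamma>0$. There is $\psi\in R[y]^n$, with coefficients of positive valuation, such that*
$$\psi(0)=p,\qquad v(F\circ\psi)\ge r,\qquad v(\det\psi'(0))\le kr+\gamma .$$

The obvious choice $\psi=p+t^{r/2}y$ gives only $(k+\frac12)r$. The improvement needs two lemmas.

**Lemma 4.** *There is no $\psi\in R[y]^n$, with coefficients of positive valuation, such that $\psi(0)=p$, $\det\psi'(0)\ne0$, and*
$$F\circ\psi=t^cH(y,t),$$
*where $0<c<r$ is rational, $v(H)\ge0$, and $h=H(\cdot,0)$ is a simple singularity at $0$.*

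*Proof.* Suppose $\psi$ exists. After a substitution $t\mapsto t^m$, all the data are holomorphic. Choose a Milnor ball $\mathbb B$ for $f$, and a Milnor ball $\mathbb B'$ and Milnor disc $\Delta'$ for $h$.

Fix a small $t\neq0$. Then $\psi_t(\mathbb B')\subset\mathbb B$. Since $c<r$, all critical values of $t^{-c}F_t$ on $\mathbb B$ lie in $\Delta'$.

Remove from $\Delta'$ the critical values of $H_t$ and of $t^{-c}F_t$. On the remaining set, $\psi_t$ induces a morphism of local systems
$$H_{n-1}\big(\mathbb B'\cap H_t^{-1}(z)\big)\longrightarrow H_{n-1}\big(\mathbb B\cap F_t^{-1}(t^cz)\big).$$
The source has finite monodromy, because $h$ is simple and $n$ is odd. The monodromy of the target is the full monodromy group of $f$, because the disc contains all $\mu$ critical values of the Morsification.

The map $\psi_t$ is locally biholomorphic at $0$, so the image contains the cycle vanishing at $p(t)$. The image is invariant under monodromy, so by (F1) the morphism is surjective. Hence $f$ has finite monodromy group. By (1), $f$ is simple, a contradiction. ∎

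The next lemma is the first step of Arnold's classification. Its main weights are those of the three parabolic singularities.

**Lemma 5.** *Let $h\in(y)^2$ be a formal power series in $n=2k+1$ variables over an algebraically closed field of characteristic zero. Let $\varepsilon>0$ be rational. In suitable formal coordinates, one of the following holds.*

1. *There are positive rational weights $w_i$, with $\sum w_i\le k+\varepsilon$, for which every monomial of $h$ has weight at least $1$.*
2. *$h$ is an ADE normal form.*

*Proof.* Write $h=h_0(y_1,\dots,y_l)+y_{l+1}^2+\dots+y_n^2$ with $h_0\in(y)^3$. Give $y_{l+1},\dots,y_n$ weight $1/2$.

If $l\ge3$, give the other variables weight $1/3$. If $l\le1$, then either $h$ is of type $A$, or $l=1$, $h_0=0$ and we take $w_1=\varepsilon$.

Let $l=2$. If $h_0\in(y)^4$, take weights $(1/4,1/4)$. Otherwise $h_0$ has order $3$. If it is not reduced, we may assume $y_1^2\mid h_0$ and take $(1/2,\varepsilon)$. If it is reduced, then by Arnold's classification [AGV] it is of type $D$ or $E$, or it lies in $(y_1,y_2^2)^3$ in suitable coordinates. In the last case take $(1/3,1/6)$. ∎

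*Proof of Proposition 3.* Put $\widetilde F(x)=F(p+x,t)-F(p,t)\in(x)^2R[[x]]$, and fix a rational $\varepsilon>0$. We consider valuation rings $R'$ of algebraically closed valued extensions of $\operatorname{Frac}R$ with value group $\mathbb R$.

Call $a\in[0,r]$ *attainable* if, for some such $R'$, there is $\phi\in R'[[y]]^n$ with $\phi(0)=0$ and
$$v(\widetilde F\circ\phi)\ge a,\qquad v(\det\phi'(0))\le(k+\varepsilon)a.\tag{5}$$
The identity map shows that $0$ is attainable.

**There is a largest attainable number.** We use Berkovich's compactness argument [Be]. Let $\mathcal A$ be the polynomial ring over $R$ whose variables are the Taylor coefficients of $\phi$. The semivaluations $\mathcal A\to[0,\infty]$ extending $v$ form a closed, hence compact, subset of $[0,\infty]^{\mathcal A}$. Each of them is induced by some pair $(R',\phi)$.

The determinant $\det\phi'(0)$ and the coefficients of $\widetilde F\circ\phi$ are elements of $\mathcal A$. So (5) is a closed condition on the semivaluation and the number $a$. The attainable numbers therefore form a compact set.

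**Transfer.** The theory of algebraically closed nontrivially valued fields is model complete [Ro]. Hence finitely many valuative inequalities between polynomials over $R$ have a solution in $R$ whenever they have one in some $R'$.

**The largest attainable number is $r$.** Suppose it is $a<r$, attained by $\phi$. Write $\widetilde F\circ\phi=\tau H$ with $v(\tau)=a$. Let $h\in(y)^2$ be the reduction of $H$ modulo the maximal ideal of $R'$. Composing $\phi$ with a lift of a coordinate change preserves (5), so we may assume that $h$ is as in Lemma 5. For weights $w$, write $t^{\eta w}y=(t^{\eta w_1}y_1,\dots,t^{\eta w_n}y_n)$.

In case 1, the finitely many coefficients of $H$ of weight less than $1$ have valuation at least $\eta$, for some rational $\eta$ with $0<\eta\le r-a$. Then $\phi(t^{\eta w}y)$ shows that $a+\eta$ is attainable. This contradicts maximality.

In case 2, $h$ is a polynomial with integer coefficients, quasihomogeneous of degree $1$ for positive weights $w_i\in\frac1N\mathbb Z$. The finitely many coefficients of $H-h$ of weight at most $1$ have positive valuation. Choose $\eta>0$ smaller than these valuations, such that $c=a+\eta$ is rational and less than $r$.

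Choose $\zeta\in R'$ with $\tau\zeta^N=t^c$, and put $\phi_1(y)=\phi(\zeta^{Nw}y)$. A coefficient of $H$ of weight $\omega$ appears in $t^{-c}\widetilde F\circ\phi_1$ multiplied by $\zeta^{N(\omega-1)}$. This factor has valuation $\eta(\omega-1)$, which is at least $\eta/N$ when $\omega>1$. Hence
$$v(\widetilde F\circ\phi_1-t^ch)\ge c+2\delta\tag{6}$$
for some rational $\delta>0$ with $c+\delta<r$.

Choose an integer $\ell$ with $\ell\delta/N\ge c+2\delta$. By transfer, there is $\phi_2\in R[y]^n$, with $\phi_2(0)=0$ and $\det\phi_2'(0)\ne0$, that satisfies (6) in degrees at most $\ell$. Put $\psi=p+\phi_2(t^{\delta w}y)$. This rescaling raises the valuation of every term of degree greater than $\ell$ by at least $c+2\delta$. Therefore
$$F\circ\psi\equiv F(p,t)+t^{c+\delta}h\pmod{t^{c+2\delta}} .$$
Since $v(F(p,t))\ge r>c+\delta$, this contradicts Lemma 4.

**Conclusion.** Thus $r$ is attainable. Choose an integer $\ell\ge r/\varepsilon$. By transfer, there is $\phi\in R[y]^n$, with $\phi(0)=0$, that satisfies (5) for $a=r$ in degrees at most $\ell$. Then $\psi=p+\phi(t^\varepsilon y)$ satisfies
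$$v(F\circ\psi)\ge r,\qquad v(\det\psi'(0))\le(k+\varepsilon)r+n\varepsilon .$$
Taking $\varepsilon$ small proves the proposition. ∎

## 5. The first inclusion of Theorem A

If $f$ is simple, then $I=Q$ and $fQ=0$, so there is nothing to prove. Assume $f$ is not simple, and fix $g\in fQ+V^{k+1}Q$.

**Lemma 6.** *For every Morse arc there is $\xi(t)\in\mathbb C\{t\}^\mu$ with $\xi(0)=g$ and*
$$\operatorname{ord}_t\sum_i\xi_i(t)\,e_i(p_j(t))\ge r\qquad(j=1,\dots,\mu).$$

*Proof.* Apply Proposition 3 with $\gamma=1/2$ to each $p_j$. Choose $m$ so that all the resulting maps are defined over $\mathbb C\{t^{1/m}\}$.

Write $g=g_1+g_2$ with $g_1\in fQ$ and $g_2\in V^{k+1}Q$. Apply Proposition 2 to $g_2$, with parameter $t^{1/m}$ and $c=mr$. It gives a single function $G$ such that, for all $j$,
$$v(G(p_j))\ge(k+1)r-\big(kr+\tfrac12\big)=r-\tfrac12 .$$
Adding a multiple of $F$ to $G$ preserves these bounds. So we may assume that $G|_{t=0}=g$ in $Q$.

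The relative Jacobian algebra is free over $\mathbb C\{t^{1/m}\}$ with basis $e_i$. Write $G=\sum\xi_ie_i$ in this algebra, and discard all nonintegral powers of $t$ from the $\xi_i$. Since $e_i(p_j)\in\mathbb C\{t\}$, this discards exactly the nonintegral powers from each $G(p_j)$. What remains has integral order at least $r-\frac12$, hence at least $r$. ∎

Let $u_1,\dots,u_\mu$ now denote the critical values of $F_\lambda$, counted with multiplicity. Their power sums $\sigma_m=\sum_ju_j^m$ are holomorphic in $\lambda$. The function
$$\Phi=\sum_{m=1}^\mu|\sigma_m|^{2\mu!/m}$$
is real analytic and comparable to $\max_j|u_j|^{2\mu!}$. By (F1), its zero set is $S$.

At a Morse critical point, $\partial u_j/\partial\lambda_i=e_i(p_j)$. So along a Morse arc, Lemma 6 gives $d\sigma_m(\xi(t))=O(t^{mr})$. Since $\Phi(\lambda(t))$ is comparable to $|t|^{2\mu!\,r}$, we obtain
$$|d\Phi(\xi(t))|=O\big(\Phi(\lambda(t))\big).\tag{7}$$

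**Lemma 7.** *For each $\varepsilon>0$ there are $C>0$ and a neighbourhood $W$ of $0$ on which*
$$|d\Phi(g)|\le\varepsilon\|d\Phi\|+C\Phi .$$

*Proof.* Let $M^\circ$ be the set of parameters with $\mu$ distinct critical values. It is the complement of a proper analytic subset. If the lemma fails, then $(0,0)$ lies in the closure of the semianalytic set
$$\big\{(\lambda,\delta)\in M^\circ\times\mathbb R_{>0}:\ |d\Phi(g)|>\varepsilon\|d\Phi\|,\ \ \delta\,|d\Phi(g)|>\Phi\big\}.$$
The curve selection lemma gives a real analytic arc $(\lambda(t),\delta(t))$ that starts at $(0,0)$ and lies in this set for $t>0$. The complexification of $\lambda(t)$ is a Morse arc. After a substitution $t\mapsto t^m$, estimate (7) gives, as $t\to0^+$,
$$|d\Phi(g)|\le|g-\xi(t)|\,\|d\Phi\|+O(\Phi)=o\big(|d\Phi(g)|\big).$$
This is impossible, since $d\Phi(g)\ne0$ for $t>0$. ∎

Fix $\varepsilon>0$. By Lemma 7, at each point of $W$ there is a vector $\xi$ with $|\xi-g|\le\varepsilon$ and $|d\Phi(\xi)|\le C\Phi$. These conditions are convex in $\xi$. A partition of unity therefore gives a smooth vector field $\xi$ on $W\setminus S$ with
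$$|\xi-g|<2\varepsilon,\qquad|d\log\Phi(\xi)|<2C .$$

Fix a small $T>0$, and start trajectories of $\xi$ at points $\lambda_l\notin S$ tending to $0$. Up to time $T$, the first bound keeps them in a compact subset of $W$, and the second keeps them from reaching $S$. So they exist up to time $T$. Their endpoints $q_l$ satisfy
$$\Phi(q_l)\le e^{2CT}\Phi(\lambda_l)\to0,\qquad|q_l-\lambda_l-Tg|\le2\varepsilon T .$$
Any limit point of the $q_l$ lies in $S$, within $2\varepsilon T$ of $Tg$.

Since $\varepsilon$ was arbitrary, $\operatorname{dist}(Tg,S)=o(T)$ as $T\to0^+$. Hence $g\in C(S)$. By (F2), this proves $fQ+\operatorname{Ann}(I)\subset C(S)$. ∎

## 6. The second inclusion, and Theorem B

From now on $f$ is arbitrary. The Varchenko–Chmutov condition [VC] is
$$g\in C(S)\ \Longrightarrow\ g\,V^\alpha Q\subset V^{\alpha+1}Q\quad\text{for all }\alpha.\tag{8}$$

We recall the argument. For $g\ne0$, choose an arc $\lambda(t)=t^mg+\cdots$ in $S$, and put $F=F_{\lambda(t)}$. The spectrum is constant along the arc. So the $V$-filtrations on the Brieskorn lattices and on the Jacobian algebras vary as subbundles [V2].

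Extend an element of $V^\alpha Q\,dx$ to a relative form $\omega$ whose Brieskorn class lies in $V^\alpha$ for all $t$. With $z$ the coordinate on the target of $F$, the Gauss–Manin connection satisfies
$$[\partial_tF\cdot\omega]=\partial_z^{-1}[\partial_t\omega]-\partial_z^{-1}\nabla_t[\omega].$$
The first term on the right vanishes in the Jacobian algebra, and the second lies in $V^{\alpha+1}$. Dividing by $mt^{m-1}$ and letting $t\to0$ gives (8).

For $g\in C(S)$, (8) and (F2) give $gI\subset V^{k+1}Q=\operatorname{Ann}(I)$. Hence $gI^2=0$. This completes the proof of Theorem A. ∎

*Proof of Theorem B.* Theorem A and (F2) give $s\le\operatorname{mod}f\le\dim Q/I^2$. At a general point of any component of $S$, the unfolding is still miniversal and the spectrum is unchanged. So the lower bound holds for every component.

By symmetry, exactly $\mu-2s$ spectral numbers lie in $(k,k+1)$. Since $k$ is odd, (F3) gives $\mu_-\ge\mu-2s$. That is, $\nu\le2s$.

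If $s=0$, then $I=Q$ and the remaining inequalities are trivial. Assume $s\ge1$. Write $Q$ as a quotient of $\mathbb C[z_1,\dots,z_\kappa]$, and let $\mathfrak i$ be the preimage of $I$. Fix a monomial order. The initial ideal of $\mathfrak i^2$ contains the square of every monomial in the initial ideal of $\mathfrak i$. These squares generate an ideal of colength $2^\kappa s$. Hence $\dim Q/I^2\le2^\kappa s$.

It remains to show that $2^\kappa\le16s$. This is clear for $\kappa\le4$. In general, the splitting lemma lets us apply (F4) to
$$\Theta_\kappa=x_1^3+\dots+x_\kappa^3+x_{\kappa+1}^2+\dots+x_n^2 .$$
Its spectral numbers are $\frac n2+\frac{2j-\kappa}6$, with multiplicity $\binom\kappa j$. Thus
$$s\ge s_\kappa:=\sum_{j\le b}\binom\kappa j,\qquad b=\Big\lfloor\frac{\kappa-3}2\Big\rfloor .$$
We have $s_3=s_4=1$, and Pascal's rule gives
$$s_{\kappa+2}=4s_\kappa+\binom\kappa{b+1}-\binom\kappa b\ge4s_\kappa .$$
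Hence $s_\kappa\ge2^{\kappa-4}$ for $\kappa\geq3$. The statement for surfaces follows from $s=p_g$ and $\kappa\le3$. ∎

## 7. Proof of Theorem C

By (F3), (F4) and the spectrum of $\Theta_\kappa$,
$$\nu(f)\ge\binom{\kappa}{\lceil\kappa/2\rceil+2}.$$
So a bound on $\nu$ bounds the corank. After splitting off squares, we may therefore fix $n$.

For a formal series $h\in(x)^2$, let $\mathfrak d(h)$ be the ideal generated by the partial derivatives of $h$ and the minors of size $n-1$ of its Hessian matrix. Let $d(h)\le\infty$ be its colength.

**Lemma 8.** $\operatorname{mod}f\le d(f)$.

*Proof.* We first show that if $g$ is integral over $J$ and $M$ is one of these minors, then $gM\in J$. Up to sign,
$$M\,dx=df_{i_1}\wedge\dots\wedge df_{i_{n-1}}\wedge dx_j,$$
where the $f_i$ are partial derivatives of $f$.

Take a log resolution $Y$ of $J$, with $J\mathcal O_Y=\mathcal O(-A)$ and $E=A_{\rm red}$. Then $g$ is a section of $\mathcal O(-A)$, each $df_i$ is a section of $\Omega^1(\log E)(-A)$, and $dx_j$ is a section of $\Omega^1(\log E)(-E)$. So $gM\,dx$ is a section of $\omega_Y(-nA)$. This says that $gM$ lies in the multiplier ideal $\mathcal J(J^n)$, which is contained in $J$ by Skoda's theorem [La, §9.6].

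Now let $0\neq g\in C(S)$, and take an arc $\lambda(t)=t^mg+\cdots$ in $S$. In a $\mu$-constant family, $\partial_tF$ is integral over the relative Jacobian ideal (Lê–Saito and Teissier; see [Gr, Theorem 1.1]). So for $t\ne0$, the function $\partial_tF/(mt^{m-1})$ annihilates $\mathfrak d(F_t)$ in the Jacobian algebra of $F_t$.

These algebras form a vector bundle over the $t$-disc, so the same holds at $t=0$. Thus $C(S)\subset\operatorname{Ann}(\mathfrak d(f)Q)$, and this space has dimension $d(f)$. ∎

**Lemma 9.** *For each $N\ge3$ there is $\ell$, depending only on $n$ and $N$, such that $d(f)\ge\ell$ implies $\nu(f)\ge2\lfloor N/6\rfloor$.*

*Proof.* Let $\Xi$ be the constructible set of $N$-jets that, in some coordinates, contain only monomials of weight at least $1$ for the weights $(1/N,1/3,1/2,\dots,1/2)$. Monomials of degree greater than $N$ automatically have weight at least $1$. So if $j^Nf\in\overline\Xi$, then (F4) gives
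$$\nu(f)\ge\nu(x_1^N+x_2^3+x_3^2)=2\lfloor N/6\rfloor .$$

We claim that every formal series $h$ with $d(h)=\infty$ has $j^Nh\in\overline\Xi$. The ideal $\mathfrak d(h)$ vanishes on a nonconstant formal arc $\gamma(t)$ through $0$. Consider $h^*(x)=h(\gamma(t)+x)$ as a series over $L=\mathbb C((t))$. It is singular along the smooth formal curve $\tau\mapsto\gamma(t+\tau)-\gamma(t)$, and its Hessian has rank at most $n-2$ there.

Make this curve the $x_1$-axis. Then $h^*\in(x_2,\dots,x_n)^2$, and its quadratic part in $x_2,\dots,x_n$ is a degenerate form over the discrete valuation ring $L[[x_1]]$. After a linear change of $x_2,\dots,x_n$ over this ring,
$$h^*\in(x_3,\dots,x_n)^2+(x_2,\dots,x_n)^3 .$$
So every polynomial vanishing on $\Xi$ vanishes at $j^Nh^*$. In the original coordinates $h^*$ has coefficients in $\mathbb C[[t]]$, and setting $t=0$ proves the claim.

The condition $d(h)\ge\ell$ is equivalent to $\dim\mathbb C[[x]]/(\mathfrak d(h)+(x)^\ell)\ge\ell$. It is therefore defined by polynomial equations in finitely many Taylor coefficients. The Nullstellensatz holds over $\mathbb C$ in countably many variables. By the claim, each of the finitely many equations of $\overline\Xi$ has a power in the ideal generated by the equations of all the conditions $d\ge\ell$. Only finitely many $\ell$ are involved, so $d(h)\ge\ell$ implies $j^Nh\in\overline\Xi$ for some $\ell$. ∎

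By Lemma 9, a bound on $\nu(f)$ bounds $d(f)$. By Lemma 8, it then bounds $\operatorname{mod}f$. The last assertion of Theorem C follows from $\nu\le2s\le2\operatorname{mod}f$. ∎

## 8. Sharpness

Every unimodal singularity has $s=1$ and $\mu_0+\mu_+=2$. So the constants in $(\mu_0+\mu_+)/2\le s\le\operatorname{mod}f$ cannot be improved.

For $f=x^{2d+1}+y^{2d+1}+z^2$ we have $I=(x,y)^{d-1}Q$, and
$$s=\frac{d(d-1)}2,\qquad\operatorname{mod}f=(d-1)(2d-1)=\dim Q/I^2 .$$
So the bound $\dim Q/I^2$ is attained for arbitrarily large modality, and the constant $2^\kappa=4$ is optimal in corank two.

For $f=x^3+y^{6d}+z^2$ we have $s=d$ and $\operatorname{mod}f=2d-1$. So the lower bound has the correct order of growth. I do not know whether $\operatorname{mod}f\ge2s-1$ always holds.

## References

* [AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, *Singularities of Differentiable Maps*, I and II, Birkhäuser.
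* [AMPW] D. Arapura, K. Matsuki, D. Patel, J. Włodarczyk, A Kawamata–Viehweg type formulation of the logarithmic Akizuki–Nakano vanishing theorem, arXiv:1806.01137.
* [Ar] V. Arnold, Normal forms for functions near degenerate critical points, the Weyl groups $A_k,D_k,E_k$ and Lagrangian singularities, Funct. Anal. Appl. 6 (1972).
* [Be] V. Berkovich, *Spectral Theory and Analytic Geometry over Non-Archimedean Fields*, AMS, 1990.
* [Du] A. Durfee, The signature of smoothings of complex surface singularities, Math. Ann. 232 (1978).
* [En] M. Entov, On the A-D-E classification of the simple singularities of functions, arXiv:alg-geom/9405007.
* [Ga] A. Gabrielov, Bifurcations, Dynkin diagrams and modality of isolated singularities, Funct. Anal. Appl. 8 (1974).
* [Gr] G.-M. Greuel, Constant Milnor number implies constant multiplicity for quasihomogeneous singularities, Manuscripta Math. 56 (1986).
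* [JKSY1] S.-J. Jung, I.-K. Kim, M. Saito, Y. Yoon, Hodge ideals and spectrum of isolated hypersurface singularities, arXiv:1904.02453.
* [JKSY2] S.-J. Jung, I.-K. Kim, M. Saito, Y. Yoon, Tjurina spectrum and graded symmetry of missing spectral numbers, arXiv:2411.17601.
* [La] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.
* [MP1] M. Mustaţă, M. Popa, Hodge ideals, Mem. Amer. Math. Soc. 262 (2019).
* [MP2] M. Mustaţă, M. Popa, Hodge ideals for $\mathbb Q$-divisors: birational approach, arXiv:1807.01932.
* [Ok] T. Okuma, The second pluri-genus of surface singularities, Compositio Math. 110 (1998).
* [Ro] A. Robinson, *Complete Theories*, North-Holland, 1956.
* [Sa1] M. Saito, On the exponents and the geometric genus of an isolated hypersurface singularity, Proc. Sympos. Pure Math. 40 (1983).
* [Sa2] M. Saito, On the structure of Brieskorn lattice, Ann. Inst. Fourier 39 (1989).
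* [Sa3] M. Saito, Hodge ideals and microlocal $V$-filtration, arXiv:1612.08667.
* [SS] J. Scherk, J. Steenbrink, On the mixed Hodge structure on the cohomology of the Milnor fibre, Math. Ann. 271 (1985).
* [St1] J. Steenbrink, Mixed Hodge structure on the vanishing cohomology, in *Real and Complex Singularities* (Oslo, 1976).
* [St2] J. Steenbrink, Semicontinuity of the singularity spectrum, Invent. Math. 79 (1985).
* [Tj] G. Tjurina, On the topological properties of isolated singularities of complex spaces, Math. USSR Izv. 2 (1968).
* [V1] A. Varchenko, A lower bound for the codimension of the stratum $\mu=\mathrm{const}$ in terms of the mixed Hodge structure, Moscow Univ. Math. Bull. 37:6 (1982).
* [V2] A. Varchenko, The complex exponent of a singularity does not change along strata $\mu=\mathrm{const}$, Funct. Anal. Appl. 16 (1982).
* [VC] A. Varchenko, S. Chmutov, Tangent cone to the stratum $\mu=\mathrm{const}$, Moscow Univ. Math. Bull. 40:1 (1985).
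* [YW] E. Yoshinaga, K. Watanabe, On the geometric genus and the inner modality of quasihomogeneous isolated singularities, Sci. Rep. Yokohama Nat. Univ. 25 (1978).
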